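\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\ad}{ad}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\FF}{\mathfrak F}
\newcommand{\VV}{\mathfrak V}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\title{On the 't Hooft limit of the Gross--Neveu model with matrix fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

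\begin{document}
\maketitle

\begin{abstract}
Let $\psi$ be a massive Majorana fermion on the Euclidean plane, with values in the traceless $N\times N$ matrices and with a quartic current--current interaction. This model is just renormalizable and asymptotically free. We construct it, without ultraviolet or volume cutoff, for every 't Hooft coupling below a threshold which does not depend on $N$. We prove that the joint cumulant of $r$ normalized traces is $O(N^{2-2r})$ and has an asymptotic expansion in powers of $N^{-2}$ to all orders, uniformly in the ultraviolet cutoff. It follows that the continuum limit and the large $N$ limit commute. Correlations decay exponentially at a rate independent of $N$, and the planar limit is not a free field. Asymptotically free planar theories were defined by 't Hooft and by Rivasseau directly at $N=\infty$, by summing planar diagrams. To our knowledge, this is the first time that such a theory is obtained as the limit of field theories at finite $N$.
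\end{abstract}

\section{Introduction}

Consider a field theory whose fields are $N\times N$ matrices and whose action is $N^2$ times a normalized trace. In 1974, 't Hooft \cite{tH74} observed that each of its Feynman diagrams can be drawn on a surface, and depends on $N$ only through the topology of this surface. If $O_1,\dots,O_r$ are normalized traces of products of fields, their joint cumulant should therefore satisfy
\begin{equation}\label{thooft}
N^{2r-2}\langle O_1;\dots;O_r\rangle\sim\sum_{h\geq0}N^{-2h}\,W^{(h)},
\end{equation}
where the leading term comes from the planar diagrams. His motivation was Yang--Mills theory, which is just renormalizable and asymptotically free. The argument is made order by order in the coupling. In particular it does not show that the theory exists at a coupling which stays fixed as $N$ grows.

Much is known when there are no ultraviolet divergences. The expansion \eqref{thooft} was proved for one-matrix integrals by Ercolani and McLaughlin \cite{EM}, and several-matrix integrals were treated by Guionnet and Maurel-Segala \cite{GMS,MS}. Chatterjee \cite{Cha} obtained the large $N$ limit of strongly coupled lattice gauge theory. In the continuum, $1/N$ expansions have been established since the work of Kupiainen \cite{Kup} for vector fields, whose limit is Gaussian.

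For asymptotically free matrix theories, the closest results are those of 't Hooft \cite{tH82,tH83} and Rivasseau \cite{Riv84}. They showed that the renormalized planar diagrams of a massive, weakly coupled theory can be summed. This sum serves as a definition of the theory at $N=\infty$. No theory is constructed at finite $N$, and the main example, $\phi^4_4$ with the wrong sign, has an unstable potential.

On the other hand, the Gross--Neveu model is asymptotically free and does exist. It was constructed by Gaw\k{e}dzki and Kupiainen \cite{GK} and by Feldman, Magnen, Rivasseau and S\'en\'eor \cite{FMRS}, and later with other methods by Disertori and Rivasseau \cite{DR} and by Duch \cite{Duch}. These works concern fields with a vector index. If one bounds the entries of a matrix field one at a time, the sums over indices are not compensated by the scaling of 't Hooft, and the admissible coupling shrinks with $N$. This obstacle was pointed out by Rivasseau \cite{Riv07}, who overcame it for a bosonic matrix integral with a single scale. The aim of this paper is to prove \eqref{thooft} for a just renormalizable theory, namely the Gross--Neveu model with fermions in the adjoint representation of $SU(N)$.

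Let us define the model. Let $\g$ be the space of traceless complex $N\times N$ matrices and $\tr=N^{-1}\Tr$. We write $z=x_1+ix_2$ and $\partial=\frac12(\partial_1-i\partial_2)$. The Dirac operator of mass $m$ and its fundamental solution are
\[
D_m=\frac1\pi\begin{pmatrix}\bar\partial& im/2\\-im/2&\partial\end{pmatrix},\qquad
S_m(x)=\begin{pmatrix}m|x|K_1(m|x|)/z& imK_0(m|x|)\\-imK_0(m|x|)&m|x|K_1(m|x|)/\bar z\end{pmatrix},
\]
where $K_0,K_1$ are the modified Bessel functions. We set $S_0=\mathrm{diag}(1/z,1/\bar z)$. The Gaussian field with covariance $\Gamma$ is a pair $\psi=(\psi_+,\psi_-)$ of traceless matrices with anticommuting entries, whose moments are given by the fermionic Wick rule and
\begin{equation}\label{cov}
\E\big[\psi_\alpha(x)_{ij}\,\psi_{\alpha'}(y)_{kl}\big]=\Gamma_{\alpha\alpha'}(x-y)\,\frac1N\Big(\delta_{il}\delta_{jk}-\frac1N\delta_{ij}\delta_{kl}\Big).
\end{equation}
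Fix a smooth real radial function $\chi$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. For an ultraviolet cutoff $\varepsilon=L^{-n}$, set $S^{(n)}=S_m\,(1-\chi(\cdot/\varepsilon))$. Let $\psi$ be the Gaussian field on $\R^2/\ell\mathbb Z^2$ whose covariance is the periodization of $S^{(n)}$. Given bare couplings $g=(g_1,\dots,g_4)$, we define
\begin{equation}\label{bare}
V_g(\psi)=\int\Big(g_1\tr(\psi_+^2\psi_-^2)+g_2\big(\tr\psi_+\psi_-\big)^2+g_3\tr(\psi_+\bar\partial\psi_++\psi_-\partial\psi_-)+ig_4\tr(\psi_+\psi_-)\Big)dx
\end{equation}
and
\[
\langle O\rangle_{N,n,\ell}=\frac{\E\big[O\,e^{-N^2V_g(\psi)}\big]}{\E\big[e^{-N^2V_g(\psi)}\big]}.
\]
The first term of \eqref{bare} is the current--current interaction, and the other three are counterterms. For $f\in C_c^\infty(\R^2;\C^2)$ we write $\psi(f)=\sum_\alpha\int f_\alpha\psi_\alpha$. A \emph{trace observable} is an expression $\tr(\psi(f_1)\cdots\psi(f_p))$ with $p\geq2$ even.

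\begin{theorem}\label{main}
There exist $L\geq2$, $m>0$ and $\lambda_0>0$ with the following property. For all $0<\lambda\leq\lambda_0$, $N\geq2$ and $n\geq1$, one can choose $g\in\R^4$ such that, uniformly in these parameters,
\begin{equation}\label{AF}
g_1=\lambda_n+O(\lambda_n^{3/2}),\quad g_2=O(\lambda_n^{3/2}),\quad g_3=O(\lambda_n),\qquad\text{where }\lambda_n=\frac1{\lambda^{-1}+2\pi\log(1/\varepsilon)},
\end{equation}
and such that the following holds for all trace observables $O_1,\dots,O_r$.
\begin{itemize}
\item The partition function does not vanish for $\ell$ large, and every moment of the smeared fields has a limit $\langle\cdot\rangle_{N,n}$ as $\ell\to\infty$.
\item The quantity $W_{N,n}=N^{2r-2}\langle O_1;\dots;O_r\rangle_{N,n}$ has a limit $W_{N,\infty}$ as $n\to\infty$, and
\begin{equation}\label{UV}
|W_{N,n}-W_{N,\infty}|\leq c/n .
\end{equation}
\item For $1\leq n\leq\infty$ there are numbers $W_n^{(h)}$, independent of $N$ and bounded by $c_h$, such that for every $H\geq0$,
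\begin{equation}\label{expansion}
\Big|W_{N,n}-\sum_{h=0}^HN^{-2h}\,W_n^{(h)}\Big|\leq\frac{c_H}{N^{2H+2}} .
\end{equation}
\end{itemize}
The constants $c$ and $c_H$ depend on the observables, but not on $\lambda$, $N$ or $n$.
\end{theorem}

We deduce this result from Theorem \ref{flow}, which describes the effective interaction at every scale. Let us comment on the statement.
\begin{itemize}
\item Equation \eqref{AF} expresses asymptotic freedom, and $\lambda$ is the renormalized 't Hooft coupling. The value of $m$ only fixes the unit of length.
\item The proof represents $W_{N,n}$ by convergent series of polynomials in $N^{-2}$. The term $W_n^{(0)}$ is obtained by setting $N^{-2}=0$ in these polynomials, that is, by keeping the planar contractions.
\item As in \cite{tH83,Riv84}, the theory is massive and weakly coupled. We prove nothing about the massless model. We do not discuss reflection positivity, which our cutoff does not preserve.
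\end{itemize}

The main idea is never to expand in matrix entries. We regard the gradient of the effective interaction as a holomorphic map on a ball of bounded operator-valued fields. The Gaussian field lies in such a ball, with a radius independent of $N$, and the renormalization group can then be controlled by Cauchy estimates. The representation of Grassmann fields by bounded operators goes back to Osterwalder and Schrader \cite{OS}. It was developed in \cite{ABDG}, and Duch \cite{Duch} used it to define norms on effective potentials. The bound uniform in $N$ is a variant of a theorem of Shlyakhtenko \cite{Shl}. We also use the fermionic tree formula of \cite{AR98}. Finally, we pass from uniform bounds to \eqref{expansion} through Markov's inequality, an idea taken from Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}.

A first consequence is that the traces factorize in the limit, whatever the relative size of $N$ and of the cutoff.

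\begin{cor}\label{planar}
For every $h$, $W_n^{(h)}$ converges to $W_\infty^{(h)}$. Moreover, to every trace observable $O$ corresponds a number $\tau(O)$ such that
\[
\big|\langle O_1\cdots O_r\rangle_{N,n}-\tau(O_1)\cdots\tau(O_r)\big|\leq c\,\Big(\frac1{N^2}+\frac1n\Big).
\]
\end{cor}

Our norms also keep track of locality, which gives a bound on the correlation length.

\begin{cor}\label{gap}
Let $O_1,O_2$ be trace observables and let $O_2^y$ be the translate of $O_2$ by $y\in\R^2$. Uniformly in $N\geq2$ and $1\leq n\leq\infty$,
\[
|\langle O_1;O_2^y\rangle_{N,n}|\leq c\,N^{-2}e^{-m|y|/4}.
\]
\end{cor}

Lastly, the interaction survives both limits. A free matrix field satisfies the planar Wick rule at $N=\infty$, and our field does not.

\begin{cor}\label{nonfree}
There are test functions $f_1,\dots,f_4$ with disjoint supports and a constant $a\neq0$ such that, with $\psi_i=\psi(f_i)$,
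\[
\tau(\tr\psi_1\psi_2\psi_3\psi_4)-\tau(\tr\psi_1\psi_2)\,\tau(\tr\psi_3\psi_4)-\tau(\tr\psi_1\psi_4)\,\tau(\tr\psi_2\psi_3)=a\lambda+O(\lambda^{3/2}).
\]
\end{cor}

Section \ref{frame} introduces the fields and the norms. Theorem \ref{main} is proved in Section \ref{proof}, and the three corollaries in Section \ref{conseq}.

\section{Framework and basic properties}\label{frame}

Throughout the paper, $c$ denotes a constant which may change from line to line and never depends on $N$.

\subsection{Anticommuting matrix fields}

\begin{defi}
\leavevmode
\begin{itemize}
\item An odd system is a norm-closed space $\mathcal O$ of bounded operators on a Hilbert space $\mathcal H$ such that $\theta\theta'=-\theta'\theta$ and $\theta\theta'\theta''\in\mathcal O$ for all $\theta,\theta',\theta''\in\mathcal O$.
\item A field over $\mathcal O$ is a $C^2$ map $\Psi=(\Psi_+,\Psi_-):\R^2\to(\g\otimes\mathcal O)^2$. Using the operator norm on $\C^N\otimes\mathcal H$, we set
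\[
|\Psi|_\kappa=\max_{\alpha,\,|a|\leq2}\ \sup_x\ e^{-\kappa|x|}\norm{\nabla^a\Psi_\alpha(x)},\qquad\norm\Psi=|\Psi|_0 .
\]
\item We write $(\Theta,\Psi)=\sum_\alpha\int\tr(\Theta_\alpha\Psi_\alpha)$, where $\tr$ acts on the matrix factor. For periodic fields, the integral is over one period.
\item A covariance is a $2\times2$ matrix function with $\Gamma(-x)^T=-\Gamma(x)$, of the form $\Gamma(x)=\int e^{ip\cdot x}\hat\Gamma(p)\,\nu(dp)$, where $\nu$ is a positive measure, $\Vert\hat\Gamma(p)\Vert=1$ and
\[
[\Gamma]=\int(1+|p|)^4\,\nu(dp)<\infty .
\]
\end{itemize}
\end{defi}

The next proposition is the source of the uniformity in $N$. Its first step follows the Casimir computation of \cite{Shl}.

\begin{prop}\label{bounded}
Let $\Gamma$ be a covariance and let $w$ be a real positive semidefinite $k\times k$ matrix with unit diagonal. Any odd system can be enlarged so as to carry fields $\zeta_1,\dots,\zeta_k$ with
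\[
\norm{\zeta_i}\leq6\,[\Gamma]^{1/2},
\]
together with a completely contractive map $\E$ which integrates out these fields by Wick's rule, the covariance between $\zeta_i$ and $\zeta_j$ being $w_{ij}\Gamma$ in the sense of \eqref{cov}.
\end{prop}

\begin{proof}
Let $a_{ij}$ be the fermionic annihilation operators of $N^2$ orthonormal vectors, and $A=\sum E_{ij}\otimes a_{ij}$. The anticommutation relations give
\[
AA^*=N-\sum_{i,l}E_{il}\otimes e_{li},\qquad e_{li}=\sum_ja_{lj}^*a_{ij}.
\]
The $e_{li}$ define the natural representation of $\mathfrak{gl}_N$ on $\Lambda(\C^N\otimes\C^N)$, whose highest weights $\mu$ have nonnegative entries. The Casimir element acts on the irreducible module $V_\mu$ by $c(\mu)=\sum_s\mu_s(\mu_s+N+1-2s)$. Hence $\sum E_{il}\otimes e_{li}$ acts on the component $V_{\mu+\epsilon_s}$ of $\C^N\otimes V_\mu$ by
\[
\tfrac12\big(c(\mu+\epsilon_s)-c(\mu)-N\big)=\mu_s+1-s\geq1-N .
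\]
Therefore $\norm A^2\leq2N$.

Choose real unit vectors $\omega_s$ with $\omega_s\cdot\omega_{s'}=w_{ss'}$, and let $\epsilon_\pm$ be the canonical basis of $\C^2$. In $L^2(\nu;\C^2)\otimes\C^k$, set
\[
u_{\alpha,x,s}(p)=e^{-ip\cdot x}\epsilon_\alpha\otimes\omega_s,\qquad v_{\alpha,x,s}(p)=e^{-ip\cdot x}\hat\Gamma(p)\epsilon_\alpha\otimes\omega_s .
\]
Then $\langle u_{\alpha,x,s},v_{\alpha',y,s'}\rangle=w_{ss'}\Gamma_{\alpha\alpha'}(x-y)$. These vectors and their first two derivatives in $x$ have norm at most $[\Gamma]^{1/2}$. We tensor this space with $M_N(\C)$, with orthonormal basis $(E_{ij})$, and pass to the fermionic Fock space. Let $\zeta_{s,\alpha}(x)$ be the traceless part of the matrix with entries
\[
N^{-1/2}\big(a(u_{\alpha,x,s}\otimes E_{ji})+a^*(v_{\alpha,x,s}\otimes E_{ij})\big).
\]
The entries anticommute because $\Gamma(-x)^T=-\Gamma(x)$, and their vacuum moments are the required ones. Taking the traceless part at most doubles the norm, so the first step gives $\norm{\zeta_s}\leq4\sqrt2\,[\Gamma]^{1/2}$.

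Finally, we tensor each element of the given odd system with the parity operator of the Fock space, which does not change the norms of fields. We take for $\E$ the partial vacuum expectation.
\end{proof}

In particular $V_g(\psi)$ is a bounded operator for finite $n$ and $\ell$, so the numerator and denominator of $\langle O\rangle_{N,n,\ell}$ are entire functions of $g$.

\subsection{Forces and their derivatives}

A multilinear map $M:\g^p\to\g$ is extended to odd systems by $M(A_1\otimes\theta_1,\dots,A_p\otimes\theta_p)=M(A_1,\dots,A_p)\otimes\theta_1\cdots\theta_p$. The symbol $D$ denotes the ordinary derivative of a map between Banach spaces.

\begin{defi}\label{force}
Let $0<\kappa\leq1$. A polynomial force is a map $F=(F_+,F_-)$ such that each $F_\alpha(\Psi)(x)$ is a finite sum of terms
\begin{equation}\label{poly}
\int M\big(\nabla^{a_1}\Psi_{\alpha_1}(x+x_1),\dots,\nabla^{a_p}\Psi_{\alpha_p}(x+x_p)\big)\,\nu(dx_1,\dots,dx_p).
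\end{equation}
Here $p$ is odd, $|a_i|\leq2$, the multilinear map $M:\g^p\to\g$ commutes with conjugation, and $\nu$ is a complex measure with $\int\sum_ie^{\kappa|x_i|}d|\nu|<\infty$. We set
\[
\norm F_{\rho,\kappa}=\sup\big\{\norm{DF_\alpha(\Psi)[\Theta](0)}\ :\ \alpha=\pm,\ \norm\Psi<\rho,\ |\Theta|_\kappa\leq1\big\},
\]
where the fields range over all odd systems. The completion for this norm is denoted by $\FF_{\rho,\kappa}$.
\end{defi}

An element of $\FF_{\rho,\kappa}$ is a holomorphic map on the ball $\norm\Psi<\rho$ which commutes with translations. On this ball,
\begin{equation}\label{basic}
\norm{F(\Psi)(x)}\leq\rho\norm F_{\rho,\kappa},\qquad\norm{DF(\Psi)[\Theta](x)}\leq e^{\kappa|x|}\,|\Theta|_\kappa\norm F_{\rho,\kappa}.
\end{equation}
We write $F_p$ for the homogeneous part of degree $p$, and also for the associated symmetric multilinear map. Cauchy's formula and polarization give
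\begin{equation}\label{homog}
\begin{split}
\norm{DF_p(\Psi)[\Theta](0)}&\leq\norm\Psi^{p-1}|\Theta|_\kappa\norm F_{1,\kappa},\\
\norm{F_p(\Theta,\Psi_2,\dots,\Psi_p)(0)}&\leq c_p\,|\Theta|_\kappa\norm{\Psi_2}\cdots\norm{\Psi_p}\norm F_{1,\kappa}.
\end{split}
\end{equation}
We say that $F$ is the gradient of $V$ if $DV(\Psi)[\Theta]=(\Theta,F(\Psi))$. The dilation and the local part of a force are defined by
\begin{align*}
(\DD_sF)(\Psi)(0)&=s^{3/2}F\big(s^{-1/2}\Psi(\cdot/s)\big)(0),\\
(\Loc F)(\Psi)(0)&=F_1\big(x\mapsto\Psi(0)+x\cdot\nabla\Psi(0)\big)(0)+F_3\big(x\mapsto\Psi(0)\big)(0).
\end{align*}
If $F$ is the gradient of $V$, then $\DD_sF$ is the gradient of $V(s^{-1/2}\Psi(\cdot/s))$. The map $\Loc$ is a projection which commutes with dilations. By \eqref{homog}, its norm on $\FF_{\rho,1}$, for $\rho\geq1$, is bounded in terms of $\rho$ only.

\begin{lemma}\label{contract}
For $R\geq1$ there is a constant $c_R$ such that for all $L\geq4R^2$,
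\[
\norm{\DD_LF}_{R,1}\leq L\norm F_{1,1},\qquad\norm{(1-\Loc)\DD_LF}_{R,1}\leq c_RL^{-1}\norm F_{1,1}.
\]
\end{lemma}

\begin{proof}
Write $\Psi^L=\Psi(\cdot/L)$, and $\Psi^0$ for the constant field $\Psi(0)$. The derivative of $\DD_LF$ at the origin is $L\,DF(L^{-1/2}\Psi^L)[\Theta^L](0)$, which gives the first bound.

For the second bound, assume $\norm F_{1,1}\leq1$, $\norm\Psi<R$ and $|\Theta|_1\leq1$. By \eqref{homog}, the degrees $p\geq5$ contribute at most $L\sum_{p\geq5}(R/\sqrt L)^{p-1}\leq2R^4/L$. Taylor's formula gives
\[
|\Theta^L-\Theta^0|_1\leq\frac cL,\qquad|\Psi^L-\Psi^0|_1\leq\frac{cR}L,\qquad\big|\Theta^L-\Theta^0-L^{-1}x\cdot\nabla\Theta(0)\big|_1\leq\frac c{L^2}.
\]
By the last inequality, degree one contributes at most $c/L$. Degree three contributes
\[
3F_3(\Theta^L-\Theta^0,\Psi^L,\Psi^L)(0)+3F_3(\Psi^L-\Psi^0,\Psi^L+\Psi^0,\Theta^0)(0),
\]
whose norm is at most $cR^2/L$.
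\end{proof}

\subsection{Traces and polynomials in $N^{-2}$}

For a permutation $\sigma$ of $\{1,\dots,p\}$, let $\#\sigma$ be its number of cycles. Let $\tr_\sigma(A_1,\dots,A_p)$ be the product over these cycles of $\tr(A_iA_{\sigma(i)}A_{\sigma^2(i)}\cdots)$.

\begin{lemma}\label{coeff}
Let $N\geq p$, and let $\omega$ be a $p$-linear form on $M_N(\C)$, invariant under simultaneous conjugation, with $|\omega(A_1,\dots,A_p)|\leq\prod\norm{A_i}$. Then $\omega=\sum_\sigma c_\sigma\tr_\sigma$ in a unique way, and $|c_\sigma|\leq(2p)^p$.
\end{lemma}

\begin{proof}
The decomposition exists by Schur--Weyl duality. Take $A_i=E_{i,\sigma(i)}\otimes I_{\lfloor N/p\rfloor}$, completed by zeros. Then $\tr_{\sigma'}(A)=0$ for $\sigma'\neq\sigma$, whereas $\tr_\sigma(A)=(\lfloor N/p\rfloor/N)^{\#\sigma}\geq(2p)^{-p}$.
\end{proof}

The following lemma is an instance of the polynomial method of \cite{CGTV}.

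\begin{lemma}\label{markov}
For $l\geq1$, let $P_l$ be a polynomial of degree at most $12l$ such that $|P_l(N^{-2})|\leq2^{-l}$ for all integers $N\geq p$. Then $\sum_lP_l(N^{-2})$ has an asymptotic expansion in powers of $N^{-2}$. Its coefficients up to order $H$, and the constant in the remainder $O(N^{-2H-2})$, are bounded in terms of $p$ and $H$ only.
\end{lemma}

\begin{proof}
Set $d=12l$, $M=4d^2+p$, $I=[0,M^{-2}]$ and $\Delta=2d^2M^2$. Markov's inequality states that $\sup_I|P'|\leq\Delta\sup_I|P|$ when $\deg P\leq d$. Every point of $I$ is within $M^{-3}$ of some $N^{-2}$ with $N\geq M$. Hence $\sup_I|P_l|\leq2^{-l}+\frac12\sup_I|P_l|$, and consequently $\sup_I|P_l^{(h)}|\leq2^{1-l}\Delta^h$ for all $h$. We claim that
\[
\Big|P_l(N^{-2})-\sum_{h\leq H}\frac{P_l^{(h)}(0)}{h!}N^{-2h}\Big|\leq(H+2)\,2^{1-l}\Big(\frac\Delta{N^2}\Big)^{H+1}.
\]
For $N\geq M$ this is Taylor's formula. For $p\leq N<M$ we have $\Delta/N^2\geq1$, and we bound the $H+2$ terms separately. Since $\Delta$ grows polynomially in $l$, we can sum over $l$.
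\end{proof}

\section{Proof of the main result}\label{proof}

\subsection{Overview of the proof}

We cut $S^{(n)}$ into $n+1$ pieces according to the distance to the origin, and integrate them one after the other. After rescaling, each of the first $n$ integrations is an analytic map $\RR_j$ on a space of forces. Its Taylor coefficients are sums over trees, in which the loops are hidden in a Gaussian expectation. By Proposition \ref{bounded} this expectation only costs a fixed part of the radius, so the series converges on a ball independent of $N$.

Lemma \ref{contract} shows that all directions contract, apart from the local terms in \eqref{bare}. A second order computation then identifies a ray along which the coupling decreases like the inverse of the scale index. We find a true trajectory close to this ray by a fixed point argument, with boundary conditions at both ends. This way of treating a marginal coupling is classical, see for instance \cite{BBS}.

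To follow the dependence on $N$, we insert a complex parameter in the fixed point equation. The $l$-th Taylor coefficient in this parameter is bounded by $2^{-l}$, and it is a polynomial of degree $O(l)$ in $N^{-2}$. Lemma \ref{markov} then gives the expansion.

\subsection{Integration of one scale}

Let $C$ and $\Gamma$ be covariances such that
\[
\norm C_\kappa=\max_{|a|\leq2}\sum_{\alpha,\alpha'}\int e^{\kappa|x|}\,|\nabla^aC_{\alpha\alpha'}(x)|\,dx<\infty .
\]
Let $\mathfrak t$ be a tree on $\{1,\dots,k\}$, rooted at $1$, and let $w\in[0,1]^{k-1}$ be indexed by its edges. Let $w^{\mathfrak t}_{ij}$ be the minimum of $w$ along the path from $i$ to $j$, with $w^{\mathfrak t}_{ii}=1$. This matrix is positive semidefinite \cite{AR95}. Let $\zeta_1,\dots,\zeta_k$ be the fields which Proposition \ref{bounded} associates with $w^{\mathfrak t}$ and $\Gamma$. Starting from the leaves, we define
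\[
F_{\mathfrak t,i}=D^{d_i}F(\Psi+\zeta_i)\big[C*F_{\mathfrak t,i_1},\dots,C*F_{\mathfrak t,i_{d_i}}\big],
\]
where $i_1,\dots,i_{d_i}$ are the children of $i$. We set
\begin{equation}\label{tree}
\TT^{(k)}_{C,\Gamma}(F)(\Psi)=\frac{(-1)^{k-1}}{(k-1)!}\sum_{\mathfrak t}\int_{[0,1]^{k-1}}\E\big[F_{\mathfrak t,1}\big]\,dw,\qquad\TT_{C,\Gamma}=\sum_{k\geq1}\TT^{(k)}_{C,\Gamma}.
\end{equation}
By Wick's rule, $\TT^{(k)}_{C,\Gamma}$ maps polynomial forces to polynomial forces. Placing a different force at each vertex turns it into a $k$-linear map. We write $\TT_C$ for $\TT_{C,C}$.

\begin{lemma}\label{ident}
Let $\Gamma$ be the $\ell$-periodization of $C$, and let $\zeta$ be Gaussian with covariance $\Gamma$. Assume that, on $\ell$-periodic fields, the polynomial force $F$ is the gradient of $V$. Then on these fields, and as a formal series in $F$, $\TT_{C,\Gamma}(F)$ is the gradient of
\[
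-N^{-2}\log\E\big[e^{-N^2V(\Psi+\zeta)}\big].
\]
\end{lemma}

\begin{proof}
The derivative of this expression in the direction $\Theta$ is
\[
\sum_{k\geq1}\frac{(-N^2)^{k-1}}{(k-1)!}\,\E\big[(\Theta,F);V;\dots;V\big],
\]
where the cumulant has $k$ arguments, all evaluated at $\Psi+\zeta$. We use the tree formula \cite{BK,AR95,AR98}. It states that such a cumulant is obtained as follows. One evaluates the $i$-th argument at $\Psi+\zeta_i$, performs one contraction with covariance $\Gamma$ along each edge of $\mathfrak t$, takes the expectation, integrates over $w$, and sums over $\mathfrak t$.

Let $U,U'$ be even functionals and let $G$ be the gradient of $U'$. By \eqref{cov}, the contraction between $U$ and $U'$ is
\begin{equation}\label{bracket}
\E\big[DU(\Psi)[\zeta]\;DU'(\Psi')[\zeta]\big]=N^{-2}DU(\Psi)\big[C*G(\Psi')\big].
\end{equation}
We apply this identity from the leaves to the root. It produces $N^{-2(k-1)}(\Theta,F_{\mathfrak t,1})$, as required.
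\end{proof}

\begin{prop}\label{step}
If $R\geq6[\Gamma]^{1/2}+2$, then $\TT^{(k)}_{C,\Gamma}$ extends to a $k$-linear map from $\FF_{R,\kappa}$ to $\FF_{1,\kappa}$, with norm at most
\[
kR^k\big(4e\norm C_\kappa\big)^{k-1}.
\]
\end{prop}

\begin{proof}
Take polynomial forces of norm at most one, $\norm\Psi<1$ and $|\Theta|_\kappa\leq1$. By Proposition \ref{bounded}, $\norm{\Psi+\zeta_i}<R-1$. We can therefore use Cauchy's formula on a polydisc of radius $1/d$. It shows that $d$ further derivatives, in directions $\Phi_1,\dots,\Phi_d$, multiply the bounds \eqref{basic} by at most $d^d\prod\norm{\Phi_i}\leq e^dd!\prod\norm{\Phi_i}$. Moreover
\[
\norm{C*G}\leq\norm C_\kappa\sup_x\norm{G(x)},\qquad|C*G|_\kappa\leq\norm C_\kappa\sup_xe^{-\kappa|x|}\norm{G(x)}.
\]
The derivative of $F_{\mathfrak t,1}$ in the direction $\Theta$ acts on one of the $k$ vertices. We use the weighted bounds on the path from this vertex to the root, and the unweighted bounds elsewhere. Since $\sum d_i=k-1$, we obtain
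\[
\norm{DF_{\mathfrak t,1}[\Theta](0)}\leq kR^k\big(e\norm C_\kappa\big)^{k-1}\prod_id_i!\,.
\]
The map $\E$ is contractive. Finally, $\sum_{\mathfrak t}\prod_id_i!/(k-1)!$ is the number of rooted plane trees with $k$ vertices, which is at most $4^{k-1}$.
\end{proof}

We now choose the scales. The functions $\varphi_s=S_s\,(\chi(\cdot/2)-\chi)$ are supported in $1\leq|x|\leq4$, and each of their derivatives is bounded uniformly in $s\geq0$. Since
\[
S_s\,\big(\chi(\cdot/2^I)-\chi\big)=\sum_{0\leq i<I}2^{-i}\varphi_{2^is}(\cdot/2^i),
\]
the norm $[\,\cdot\,]$ of the left side is bounded by a constant $\gamma_*$, for all $s\geq0$ and $1\leq I\leq\infty$. We fix once and for all $R=6(\gamma_*+1)^{1/2}+2$, and a power of two $L\geq\max(4R^2,2Rc_R)$. For $0<m\leq1$, set
\[
C_0=S_m\,(1-\chi),\qquad C_j=S_{mL^{-j}}\,\big(\chi(\cdot/L)-\chi\big)\quad(1\leq j\leq\infty).
\]
These covariances vanish near the origin, satisfy $[C_j]\leq\gamma_*$, and
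\begin{equation}\label{slices}
S^{(n)}(x)=\sum_{j=0}^nL^jC_j(L^jx).
\end{equation}
For $1\leq j\leq\infty$, the renormalization map is $\RR_j=\DD_L\circ\TT_{C_j}$. By Proposition \ref{step} and Lemma \ref{contract}, its term of order $k$, denoted by $\RR_j^{(k)}$, has norm at most $c^k$ on $\FF_{R,1}$, uniformly in $j$ and $m$. We write $T_j$ for the linear term, $Q_j$ for the symmetric bilinear term, $T=T_\infty$ and $Q=Q_\infty$. The last integration $\TT_{C_0}$ maps a ball of $\FF_{R,1}$, whose radius depends only on $m$, analytically into $\FF_{1,m/2}$.

\subsection{The flow of the effective force}

The covariances $C_j$ are invariant under the rotations and the reflection
\begin{equation}\label{sym}
\Psi_\pm(z)\mapsto e^{\pm i\vartheta/2}\Psi_\pm(e^{i\vartheta}z),\qquad(\Psi_+,\Psi_-)(z)\mapsto(\Psi_-,-\Psi_+)(\bar z).
\end{equation}
Consider the polynomial forces with compactly supported measures which, on compactly supported fields, are gradients of potentials invariant under \eqref{sym}. Let $\VV$ be their closure in $\FF_{R,1}$. From now on, $\norm\cdot$ denotes the norm of this space when applied to a force. Let $e_1,\dots,e_4\in\VV$ be the gradients of the four terms of \eqref{bare}. For instance $e_1(\Psi)=([\Psi_+,\Psi_-^2],[\Psi_-,\Psi_+^2])$, so that $\norm{e_1}\leq c$. We set
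\[
\LL_q=\C e_1+\C e_2,\qquad\LL_z=\C e_3,\qquad\LL_\mu=\C e_4,\qquad\LL=\LL_q\oplus\LL_z\oplus\LL_\mu .
\]

\begin{defi}
Consider finite sums of terms \eqref{poly} in which $\nu$ does not depend on $N$ and $M=N^{-2h}M'$, where $h\geq0$ is an integer and $p+2h\leq k$. Here $M'$ is a linear combination, with coefficients independent of $N$, of products of the arguments and of normalized traces of such products. A family of forces indexed by $N\geq2$ has weight at most $k$ if it is a limit of such sums, uniformly in $N$.
\end{defi}

\begin{theorem}\label{flow}
Set $\beta=2\pi\log L$ and $t_j=(\beta\lambda)^{-1}+j$. There exist $m,\lambda_0>0$, independent of $N$, and $v\in\beta^{-1}e_1+\LL_z$ with $\norm v\leq c$, such that the following holds. For $0<\lambda\leq\lambda_0$ and $1\leq n\leq\infty$, there is a sequence $(u_j)_{0\leq j\leq n}$ in $\VV$ with $u_{j-1}=\RR_j(u_j)$ which has the properties below.
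\begin{itemize}
\item For every $j$, $\norm{u_j-v/t_j}\leq t_j^{-3/2}$.
\item If $n$ is finite, then $u_n$ is a real combination of $e_1,\dots,e_4$ and depends continuously on $\lambda$.
\item The force $G_n=\TT_{C_0}(u_0)$ satisfies $\norm{G_n-G_\infty}_{1,m/2}\leq c/n$.
\item One has $G_n=\sum_{l\geq1}G_n^{[l]}$, where $G_n^{[l]}$ has weight at most $24l$ and $\Vert G_n^{[l]}\Vert_{1,m/2}\leq2^{-l}$.
\end{itemize}
\end{theorem}

The proof relies on two lemmas, which describe the linear and the quadratic part of $\RR_j$. Until $m$ is chosen, constants do not depend on $m$.

\begin{lemma}\label{linear}
The maps $\RR_j^{(k)}$ preserve $\VV$. There is a $T$-invariant decomposition
\[
\VV=\LL_q\oplus\LL_z\oplus\LL_\mu\oplus\VV_s
\]
with projections of norm at most $c$. One has $T=1$ on $\LL_q\oplus\LL_z$, $T=L$ on $\LL_\mu$, and $\Vert T^i|_{\VV_s}\Vert\leq c2^{-i}$. Moreover $T_j=T$ on $\LL$, and
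\begin{equation}\label{masspert}
\norm{T_j-T}+\norm{Q_j-Q}\leq c\sqrt m\,2^{-j}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be one of the polynomial forces which define $\VV$. By a partition of unity, it is also a gradient on periodic fields. Since its measures and $C_j$ have compact support, $\TT^{(k)}_{C_j}(F)$ does not change if we periodize the Gaussian covariance with a large enough period. Hence it is a gradient by Lemma \ref{ident}, and it is invariant because $C_j$ is. This proves the first assertion.

Next we show that $\Loc\VV=\LL$. The three parts of $\Loc F$ are the limits, as $s\to\infty$,
\[
\lim\DD_sF_3,\qquad F'=\lim s^{-1}\DD_sF_1,\qquad\lim\,(\DD_sF_1-sF').
\]
Thus $\Loc F$ is the gradient of an invariant local potential. This potential has a quartic part without derivatives and a quadratic part with at most one derivative. By Schur--Weyl duality it is built from traces, and $\tr\Psi_\pm=\tr\Psi_\pm^2=0$. Rotation invariance leaves only
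\[
\tr(\Psi_+^2\Psi_-^2),\quad(\tr\Psi_+\Psi_-)^2,\quad\tr(\Psi_+\Psi_-\Psi_+\Psi_-),\quad\tr(\Psi_+\bar\partial\Psi_+),\quad\tr(\Psi_-\partial\Psi_-),\quad\tr(\Psi_+\Psi_-).
\]
The reflection changes the sign of the third term and exchanges the fourth and the fifth. We are left with \eqref{bare}.

Since $C_j$ vanishes near the origin, $\TT^{(1)}_{C_j}$ is the identity on $\LL$. So $T_j=\DD_L$ on $\LL$, which gives the eigenvalues $1$ and $L$. Let $\mathcal K$ be the restriction of $(1-\Loc)T$ to $\VV\cap\ker\Loc$. By Lemma \ref{contract} and Proposition \ref{step}, $\norm{\mathcal K}\leq Rc_R/L\leq1/2$. Define
\begin{equation}\label{graph}
\eta=-\sum_{i\geq0}(T|_\LL)^{-i-1}\Loc\,T\,\mathcal K^i,\qquad\VV_s=(1+\eta)(\VV\cap\ker\Loc).
\end{equation}
Then $T(1+\eta)=(1+\eta)\mathcal K$, and the projection onto $\VV_s$ along $\LL$ is $(1+\eta)(1-\Loc)$. The components of an element of $\LL$ are the three parts of its local part, so they are bounded by \eqref{homog}.

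Finally, $C_j-C_\infty$ is supported in a fixed annulus, and each of its derivatives is $O((mL^{-j})^{1/2})$. Proposition \ref{step} therefore applies to $C=\Gamma=C_\infty+s(C_j-C_\infty)$ for complex $|s|\leq c^{-1}(mL^{-j})^{-1/2}$. The terms of \eqref{tree} are polynomial in $s$ on polynomial forces, and Cauchy's formula gives \eqref{masspert}. If this disc has radius less than $2$, then \eqref{masspert} follows from the uniform bounds.
\end{proof}

We write $u=u^q+u^z+u^\mu+u^s$ for this decomposition. We call $u^\circ=u^q+u^z$ the marginal part, and set $u^\perp=u^\mu+u^s$. For marginal $u,u'$, let $B(u,u')=Q(u,u')^\circ$. The next lemma is the one-loop computation. In perturbation theory, the flow of the two quartic couplings was studied in \cite{CJTU,CN}.

\begin{lemma}\label{oneloop}
One has $B(u,u')=B(u^q,u'^q)$. There is a projection $\Pi$ of $\LL_q$, with $\Pi e_1=e_1$, such that
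\[
B(e_1,u)^q=\beta\,(2-\Pi)u\qquad(u\in\LL_q).
\]
\end{lemma}

\begin{proof}
Let $u$ be marginal, with potential $V$, and set $C=S_0\,(\chi(\cdot/L^k)-\chi)$. Gaussian convolutions compose by adding covariances. Lemma \ref{ident}, on a large torus, thus shows that the second order term of the $k$-th iterate of $\RR_\infty$ is
\[
\sum_{0\leq i<k}T^iQ(u,u)=\DD_{L^k}\TT^{(2)}_C(u).
\]
Apply $\Loc$ and keep the marginal part. By Lemma \ref{linear}, the left side becomes $kB(u,u)+O(1)$. Hence
\begin{equation}\label{Blimit}
B(u,u)=\lim_{k\to\infty}k^{-1}\big(\Loc\TT^{(2)}_C(u)\big)^\circ,
\end{equation}
where $\TT^{(2)}_C(u)$ is the gradient of $-\frac12N^2\,\E[V;V]$.

Two kinetic vertices joined by one line give a quadratic term with two derivatives. A kinetic and a quartic vertex joined by one line give a quartic term with a derivative. Joined by two lines, they give a local quadratic term without derivatives. None of these terms has a marginal local part, which proves the first assertion.

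Let $(t^a)$ be a Hermitian basis of $\g$ with $\Tr t^at^b=\delta_{ab}$, and write $\Psi_\pm=N^{-1/2}\sum\Psi^a_\pm t^a$. In these coordinates the Gaussian field has covariance $\delta_{ab}C$. For an antisymmetric matrix $X$, set $J_\pm^X=\frac12\sum X_{ab}\Psi_\pm^a\Psi_\pm^b$, and identify $J_+^XJ_-^Y$ with $X\otimes Y$. We represent $u\in\LL_q$ by the tensor $U$ such that $N^2V=\int U$.

On constant fields, a single contraction between $J_\pm^X(x)$ and $J_\pm^{X'}(y)$ gives $C_{\pm\pm}(x-y)J_\pm^{[X,X']}$. The quartic terms of $\E[V;V]$ have two contractions. Now $C$ is diagonal, $\int C_{++}^2=\int C_{--}^2=0$, and $\int C_{++}C_{--}=2\pi k\log L+O(1)$. So \eqref{Blimit} gives
\begin{equation}\label{BUU}
B(U,U')^q=-\frac\beta2\,[U,U'],\qquad[X\otimes Y,X'\otimes Y']=[X,X']\otimes[Y,Y'].
\end{equation}

Let $X^a=\ad(it^a)$, so that $[X^a,X^b]=\sum_cf_{abc}X^c$, $X^a_{cb}=f_{abc}$ and $\sum_{a,b}f_{abc}f_{abd}=2N\delta_{cd}$. Then $\Psi_\pm^2=\frac iN\sum_aJ_\pm^{X^a}t^a$, and hence $e_1$ is represented by $-N^{-1}\sum_aX^a\otimes X^a$. Let $P$ be the orthogonal projection of the antisymmetric matrices onto the span of the $X^a$. For antisymmetric $Y$, the Jacobi identity gives
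\[
\sum_aX^aYX^a=-\frac12\sum_aX^a\sum_{b,c}X^a_{bc}Y_{bc}=-N\,PY .
\]
Together with $\sum_a(X^a)^2=-2N$, this yields $-\sum_a[X^a,[X^a,Y]]=2N(2-P)Y$. Since $U$ is invariant under conjugation, $(1\otimes\ad X^a)U=-(\ad X^a\otimes1)U$. Therefore
\[
\Big[\sum_aX^a\otimes X^a,\,U\Big]=2N\,(2-P\otimes1)\,U .
\]
By \eqref{BUU}, the lemma holds with $\Pi=P\otimes1$. This map preserves $\LL_q$ because $B(e_1,\cdot)^q$ does.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
Set $v=\beta^{-1}e_1+\beta^{-2}B(e_1,e_1)^z$. By Lemma \ref{oneloop},
\[
B(v,v)=v,\qquad2B(v,u)^q=(4-2\Pi)u^q,\qquad\norm v+\norm\Pi\leq c .
\]
We look for a solution $u_j=v/t_j+\delta_j$. For a complex parameter $|\xi|\leq2$, define
\[
r_j(\delta,\xi)=\xi\Big(T_ju_j+Q_j(u_j,u_j)+\sum_{k\geq3}\xi^k\RR_j^{(k)}(u_j)-\frac v{t_{j-1}}-T\delta_j-\frac2{t_j}B(v,\delta_j^\circ)\Big).
\]
With $r_j=r_j(\delta,1)$, the equation $u_{j-1}=\RR_j(u_j)$ reads
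\begin{equation}\label{lineq}
\delta_{j-1}=T\delta_j+\frac2{t_j}B(v,\delta_j^\circ)+r_j .
\end{equation}

\emph{The linear problem.} We impose $\delta_0^q=\delta_0^\mu=0$ and, for finite $n$, $\delta_n^z=\delta_n^s=0$. For a given sequence $r$, the solution $\delta=\mathcal Sr$ of \eqref{lineq} is
\begin{align*}
\delta_j^q&=-\sum_{l=1}^j\prod_{i=l}^j\Big(1+\frac{4-2\Pi}{t_i}\Big)^{-1}r_l^q,&
\delta_j^\mu&=-\sum_{l=1}^jL^{l-j-1}r_l^\mu,\\
\delta_j^z&=\sum_{l=j+1}^n\Big(\frac2{t_l}B(v,\delta_l^q)^z+r_l^z\Big),&
\delta_j^s&=\sum_{l=j+1}^nT^{l-j-1}r_l^s .
\end{align*}
We use the same formulas for $n=\infty$. For $b\in\{\frac12,\frac32\}$, define
\[
\norm\delta_b=\sup_j\big(t_j^b\Vert\delta_j^\circ\Vert+t_j^{b+1/4}\Vert\delta_j^\perp\Vert\big),\qquad
\norm r_b'=\sup_j\Big(\frac{t_j^b\Vert r_j^\circ\Vert}{t_j^{-1}+2^{-j}}+t_j^{b+1/4}\Vert r_j^\perp\Vert\Big).
\]
Since $\Pi$ is a bounded projection, the product in $\delta_j^q$ has norm at most $c\,(t_l/t_j)^2$. For $t_0\geq2$ we also have
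\[
\sum_{l\leq j}t_l^{2-b}(t_l^{-1}+2^{-l})\leq c\,t_j^{2-b},\qquad\sum_{l>j}t_l^{-b}(t_l^{-1}+2^{-l})\leq c\,t_j^{-b},\qquad\frac{t_j}{t_l}\leq1+|j-l| .
\]
These three inequalities control $\delta^q$, $\delta^z$ and $\delta^\perp$ respectively. We obtain $\norm{\mathcal Sr}_b\leq c\norm r_b'$, uniformly in $n$ and $t_0$.

\emph{The fixed point.} From $T_jv=v$, $B(v,v)=v$ and \eqref{masspert}, we get
\[
\Vert r_j(0,\xi)^\circ\Vert\leq c\,t_j^{-2}(t_j^{-1}+2^{-j}),\qquad\Vert r_j(0,\xi)^\perp\Vert\leq c\,t_j^{-2}.
\]
Hence $\norm{\mathcal Sr(0,\xi)}_{3/2}\leq c\,t_0^{-1/4}$. Let $t_0$ be large and $\norm\delta_{3/2}\leq1$. The derivative of $r_j$ in a direction $y=(y_j)$ is
\[
\xi\,(T_j-T)y_j^\perp+\frac{2\xi}{t_j}\Big((Q_j-Q)(v,y_j)+Q(v,y_j^\perp)+Q(v,y_j^\circ)^\perp\Big)+O\big(t_j^{-3/2}\norm{y_j}\big).
\]
If $\norm y_b\leq1$, its marginal part is at most $c\,t_j^{-b-1/4}(t_j^{-1}+2^{-j})$, and its other part is at most $c\,(\sqrt m+t_j^{-3/4})\,t_j^{-b-1/4}$. So on this ball the map $\delta\mapsto\mathcal Sr(\delta,\xi)$ has Lipschitz constant at most $c\,(\sqrt m+t_0^{-1/4})$, for both norms $\norm\cdot_b$.

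We now choose $m$, and then $\lambda_0$, so that this constant is at most $1/2$ and $\norm{\mathcal Sr(0,\xi)}_{3/2}\leq1/4$. The map has a unique fixed point $\delta(\xi)$ in the ball, and $\norm{\delta(\xi)}_{3/2}\leq1/2$. It is holomorphic in $\xi$ and, for finite $n$, continuous in $\lambda$. Taking $\xi=1$ gives the sequence $(u_j)$ and the first assertion. For finite $n$ we have $u_n\in\LL$, because $\delta_n^s=0$.

To see that the couplings are real, conjugate the measures and the coefficients of the traces in a force, and then substitute $z\mapsto\bar z$ and $\Psi_-\mapsto-\Psi_-$. This is an antilinear isometry, as one sees by passing to the conjugate Hilbert space. It preserves the $C_j$ and the $e_i$, so it commutes with the construction at $\xi=1$. By uniqueness it fixes $u_n$.

\emph{Removal of the cutoff.} Let $\delta^\infty$ be the solution for $n=\infty$. Its restriction to $0\leq j\leq n$ solves the fixed point equation at level $n$, up to the additional term $(\delta_n^\infty)^z+T^{n-j}(\delta_n^\infty)^s$. The norm $\norm\cdot_{1/2}$ of this term is at most $c/t_n$. By the contraction in this norm, the two values of $u_0$ differ by at most $c/n$. We decrease $\lambda_0$ so that the points $\xi u_0(\xi)$, $|\xi|\leq2$, lie in a ball on which $\TT_{C_0}$ is Lipschitz and bounded by one. The third assertion follows.

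\emph{The weights.} In the basis $(t^a)$, a Wick contraction is computed by one of the two rules
\[
\frac1N\sum_at^aAt^a=\tr(A)\,I-N^{-2}A,\qquad\frac1N\sum_at^a\tr(t^aA)=N^{-2}\big(A-\tr(A)\,I\big).
\]
It lowers $p$ by two and raises $h$ by at most one. So the weight of a multilinear term of \eqref{tree} is at most the sum of the weights of its arguments. Dilations and the three parts of $\Loc$ do not increase the weight. Neither do the projections of Lemma \ref{linear}, since the series \eqref{graph} converges uniformly in $N$.

The force $e_1$ has weight at most $3$. Hence $v$ has weight at most $6$, and $\Pi=2-\beta^{-1}B(e_1,\cdot)^q$ increases weights by at most $3$. The products which appear in $\mathcal S$ are of the form $a+a'\Pi$, with numbers $a,a'$ independent of $N$. Consequently $\mathcal S$ increases weights by at most $12$.

Write $\delta(\xi)=\sum_{l\geq1}\xi^l\delta^{[l]}$. We show by induction that each $\delta_j^{[l]}$ has weight at most $24l$. In the coefficient of $\xi^l$ in $r_j(\delta(\xi),\xi)$, the terms of order at most two have weight at most $24(l-1)+12$. The term of order $k\geq3$ has weight at most $24(l-k-1)+6k$, which is smaller. Applying $\mathcal S$ completes the induction.

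Finally, let $G_n^{[l]}$ be the coefficient of $\xi^l$ in $\TT_{C_0}(\xi u_0(\xi))$. Its norm is at most $2^{-l}$ by Cauchy's formula. Its weight is at most $\max_{1\leq k\leq l}\big(24(l-k)+6k\big)\leq24l$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We choose $g$ so that $u_n=g_1e_1+g_2e_2+g_3e_3+L^{-n}g_4e_4$. Thus $u_n$ is the gradient of $V_g$ in the variable $\Psi$ defined by $\psi(x)=L^{n/2}\Psi(L^nx)$. For $N\geq4$, Lemma \ref{coeff} applied to constant fields shows that the coefficients of $e_1$ and $e_2$ in an element of $\LL_q$ are bounded by $c$ times its norm. For $N=2,3$, such coefficients can be chosen by equivalence of norms. Since $\lambda_n=(\beta t_n)^{-1}$, Theorem \ref{flow} gives \eqref{AF}.

Let $\theta_1,\dots,\theta_p$ be the creation operators of an orthonormal basis of $\C^p$. Given test functions $f_i$ and matrices $A_i\in M_N(\C)$, set
\[
\Theta=\sum_if_i\,(A_i-\tr A_i)\otimes\theta_i,\qquad\Psi=S^{(n)}*\Theta,
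\]
with $S^{(\infty)}=S_m$. For a force $G$, define
\begin{equation}\label{gen}
\mathcal G(G,\Theta)=\frac12(\Psi,\Theta)-\sum_{k<p}\frac1{k+1}\big(\Psi,G_k(\Psi)\big),
\end{equation}
where $G_k$ is the homogeneous part of degree $k$.

\begin{lemma}\label{volume}
For finite $n$, the partition function does not vanish for large $\ell$, and
\[
\lim_{\ell\to\infty}\big\langle e^{N^2(\psi,\Theta)}\big\rangle_{N,n,\ell}=e^{N^2\mathcal G(G_n,\Theta)}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_j$ be the periodization of $C_j$ with period $\ell L^j$. As $\ell\to\infty$, the Riemann sum $[\Gamma_j]$ tends to $[C_j]$, so Proposition \ref{step} applies for large $\ell$. Moreover $\Gamma_j$ tends to $C_j$ locally uniformly, together with its derivatives. By dominated convergence, $\TT^{(k)}_{C_j,\Gamma_j}(F)$ tends to $\TT^{(k)}_{C_j}(F)$ for polynomial $F$. By density and the uniform bounds, $\TT_{C_j,\Gamma_j}$ tends to $\TT_{C_j}$ uniformly on compact subsets of the ball of convergence given by Proposition \ref{step}.

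For $u\in\LL$, let $G^\ell(u)$ be the result of the $n+1$ integrations performed with the $\Gamma_j$. It is holomorphic on the open set $U_\ell\subset\LL$ on which every iterate lies in the corresponding ball. By Theorem \ref{flow}, the set $\{u_n(\lambda'):0<\lambda'\leq\lambda\}\cup\{0\}$ is compact and connected. For large $\ell$ it is thus contained in $U_\ell$, and $G^\ell(u_n)$ tends to $G_n$.

Let $V$ be the bare potential associated with $u$, and $Z(u)=\E[e^{-N^2V}]$. We periodize $\Theta$. By \eqref{bracket} and Wick's rule,
\[
\E\big[e^{N^2(\psi,\Theta)}e^{-N^2V(\psi)}\big]=e^{\frac12N^2(\Psi,\Theta)}\,\E\big[e^{-N^2V(\psi+\Psi)}\big].
\]
Together with \eqref{slices} and Lemma \ref{ident}, this shows that
\begin{equation}\label{torus}
\E\big[e^{N^2(\psi,\Theta)}e^{-N^2V(\psi)}\big]=Z(u)\,e^{N^2\mathcal G(G^\ell(u),\Theta)}
\end{equation}
as power series in $u$. Both sides are holomorphic, so \eqref{torus} holds on the connected component of $0$ in $U_\ell$, and in particular at $u_n$.

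Suppose that $Z(u_n)=0$. By \eqref{torus}, $\E[Oe^{-N^2V}]$ vanishes for every polynomial $O$ in the entries of the smeared fields. But $e^{N^2V}$ is a norm limit of such polynomials, which is a contradiction.

It remains to let $\ell\to\infty$ in \eqref{torus}. The periodization of $\Psi$ stays bounded and converges to $\Psi$ locally in $C^2$. Its restriction to the centered period converges in $L^1$. By \eqref{homog}, $\mathcal G(G^\ell(u_n),\Theta)$ tends to $\mathcal G(G_n,\Theta)$.
\end{proof}

This proves the first assertion of Theorem \ref{main}. Let $\omega_n(A_1,\dots,A_p)$ be the coefficient of $\theta_1\cdots\theta_p$ in $\mathcal G(G_n,\Theta)$. By Lemma \ref{volume},
\begin{equation}\label{entries}
\big\langle\tr(\psi(f_1)A_1);\dots;\tr(\psi(f_p)A_p)\big\rangle_{N,n}=\pm N^{2-2p}\,\omega_n(A_1,\dots,A_p),
\end{equation}
with a sign which depends only on $p$. The form $\omega_n$ is invariant under conjugation. The functions $S^{(n)}*f_i$ are bounded in $C^2$ and in $L^1$, and they converge in these norms at rate $L^{-n}$. Since $\norm{\theta_1\cdots\theta_p}=1$, Theorem \ref{flow} and \eqref{homog} give
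\begin{equation}\label{omega}
|\omega_n(A)|\leq c\prod_i\norm{A_i},\qquad|\omega_n(A)-\omega_\infty(A)|\leq\frac cn\prod_i\norm{A_i}.
\end{equation}

Let $N\geq p$ and write $\omega_n=\sum_\sigma c_\sigma\tr_\sigma$. By Lemma \ref{coeff}, the $c_\sigma$ are bounded and converge at rate $1/n$, uniformly in $N$. The contribution of the first term of \eqref{gen} to $c_\sigma$ does not depend on $N$. The contribution of $G_n^{[l]}$ is at most $c\,2^{-l}$, and it is a polynomial in $N^{-2}$ of degree at most $12l$. Indeed this holds for the finite sums in the definition of the weight, and a pointwise limit of polynomials of bounded degree is such a polynomial. By Lemma \ref{markov}, each $c_\sigma$ has an expansion in powers of $N^{-2}$ to all orders, uniformly in $n$ and $\lambda$.

It remains to pass to traces. Suppose that $O_1,\dots,O_r$ contain $p$ fields in total, and let $\gamma$ be the permutation whose $r$ cycles describe these traces. We expand the traces in entries and use the formula of Leonov and Shiryaev for cumulants of products \cite[Chapter 5]{MiSp}. It expresses $\langle O_1;\dots;O_r\rangle$ as a sum over the partitions $\pi$ of $\{1,\dots,p\}$ whose blocks connect all the cycles of $\gamma$. Each term is the product of the cumulants of the blocks, here with a fermionic sign.

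We insert \eqref{entries}, using $\psi_{ab}=N\tr(\psi E_{ba})$. Let $\sigma$ be a permutation which preserves each block of $\pi$. The sum over the indices gives $N^{\#(\gamma\sigma)}$, and therefore
\begin{equation}\label{cumul}
W_{N,n}=\sum_{\pi,\sigma}\pm N^{\epsilon(\pi,\sigma)}\prod_{I\in\pi}c_{\sigma|_I},\qquad\epsilon(\pi,\sigma)=2|\pi|-p-\#\sigma+\#(\gamma\sigma)+r-2,
\end{equation}
where $c_{\sigma|_I}$ is computed with the test functions of the block $I$. Let $d$ be the number of orbits of the group generated by $\gamma$ and $\sigma$. Euler's formula states that $r+\#\sigma+\#(\gamma\sigma)=p+2d-2h$ for an integer $h\geq0$, see again \cite[Chapter 5]{MiSp}. Hence
\begin{equation}\label{expo}
\epsilon(\pi,\sigma)=-2h-2\big(\#\sigma-|\pi|-(d-1)\big).
\end{equation}
The partition $\pi$ is obtained from the cycles of $\sigma$ by $\#\sigma-|\pi|$ mergers, and these must connect the $d$ orbits. So $\epsilon(\pi,\sigma)$ is even and nonpositive.

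For $N\geq p$, the quantity $W_{N,n}$ is thus a fixed polynomial in $N^{-2}$ and in the coefficients $c_\sigma$. This proves \eqref{UV} and \eqref{expansion}. For the finitely many $N<p$, both follow from \eqref{entries} and \eqref{omega} after increasing the constants. \qed

\section{Consequences}\label{conseq}

\subsection{Proof of Corollary \ref{planar}}

By \eqref{UV} and \eqref{expansion}, for every $N$,
\[
|W_n^{(h)}-W_\infty^{(h)}|\leq N^{2h}\Big(\frac cn+\sum_{h'<h}|W_n^{(h')}-W_\infty^{(h')}|\Big)+\frac{2c_h}{N^2}.
\]
Letting $n$ and then $N$ go to infinity proves the first assertion, by induction on $h$.

Let $\tau(O)$ be the coefficient $W_\infty^{(0)}$ for the single observable $O$. Then $\langle O\rangle_{N,n}$ differs from $\tau(O)$ by at most $c\,(N^{-2}+n^{-1})$. Every cumulant of at least two trace observables is at most $cN^{-2}$. The second assertion follows from the expression of moments in terms of cumulants.

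\subsection{Proof of Corollary \ref{gap}}

The constants in \eqref{omega} do not change when test functions are translated. In \eqref{cumul} with $r=2$, some block of $\pi$ contains a test function $f_i$ of $O_1$ and a test function $f_j$ of $O_2^y$. By Lemma \ref{coeff}, it is enough to show that the form $\omega_n$ of this block has norm at most $ce^{-m|y|/4}$. The same estimate also covers the finitely many $N<p$.

Set $\kappa=m/2$ and $\phi_k=S^{(n)}*f_k$. The function $\phi_i$ and its derivatives are $O(e^{-3m|x|/4})$, uniformly in $n$, and the same holds for $\phi_j$ around $y$. This gives the claim for the first term of \eqref{gen}. It also gives
\[
|\phi_i(x+\cdot)|_\kappa\leq ce^{-\kappa|x|},\qquad|\phi_j(x+\cdot)|_\kappa\leq ce^{-\kappa|x-y|}.
\]
The rest of $\omega_n$ is a finite sum of integrals over $x$. In each of them, one of the $\phi_k(x)$ multiplies a homogeneous part of $G_n$, applied to the other functions and evaluated at $x$. We use \eqref{homog}. If $k=i$, the integrand is at most $c\,|\phi_i(x)|e^{-\kappa|x-y|}$, and the case $k=j$ is symmetric. Otherwise we may put the weighted norm on either $\phi_i$ or $\phi_j$, and the integrand is at most
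\[
c\,|\phi_k(x)|\min\big(e^{-\kappa|x|},e^{-\kappa|x-y|}\big)\leq c\,|\phi_k(x)|\,e^{-\kappa|y|/2}.
\]
In every case, the integral is at most $ce^{-m|y|/4}$.

\subsection{Proof of Corollary \ref{nonfree}}

We use \eqref{cumul} with $r=1$ and $p=4$. By \eqref{expo}, the exponent vanishes exactly when $h=0$ and the blocks of $\pi$ are the cycles of $\sigma$. Blocks of odd size do not contribute. We are left with the two noncrossing pairings, and with the single block with $\sigma=\gamma^{-1}$. Hence the left side of the corollary is, up to a fixed sign, the limit of $c_\sigma$ as $N\to\infty$, for $\sigma=\gamma^{-1}$ and $n=\infty$.

Since $C_0$ vanishes near the origin, Theorem \ref{flow} gives $G_\infty=v/t_0+O(\lambda^{3/2})$, uniformly in $N$. The cubic part of $v/t_0$ is $\lambda e_1$. By \eqref{gen} and Lemma \ref{coeff}, we obtain $c_\sigma=\lambda\,\Lambda(f_1,\dots,f_4)+O(\lambda^{3/2})$, where
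\[
\Lambda(f_1,\dots,f_4)=\sum_{i=1}^4\pm\int\phi_{i,+}\,\phi_{\sigma(i),+}\,\phi_{\sigma^2(i),-}\,\phi_{\sigma^3(i),-}\,dx,\qquad\phi_i=S_m*f_i .
\]
Take a nonzero real function $\phi\in C_c^\infty(\R^2)$, and set $f_1=f_2=D_m(\phi,0)$ and $f_3=f_4=D_m(0,\phi)$. Exactly one term survives, and $\Lambda=\pm\int\phi^4\neq0$.

Since $S_m$ is integrable, the form $\Lambda$ has a locally integrable kernel on $(\R^2)^4$. This kernel is nonzero, and the set where two of the four points coincide has measure zero. Consequently $\Lambda$ is nonzero on some test functions with disjoint supports, which completes the proof.

\end{document}
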